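# A quantitative support theorem for singular stochastic PDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the probability that the BPHZ model of a subcritical singular stochastic PDE driven by white noise lies within distance $\varepsilon$ of a renormalised smooth control. If $|\mathfrak s|$ is the scaled dimension and the noise is measured with a loss $\kappa$ of regularity, this probability is at most $\exp(-c\varepsilon^{-|\mathfrak s|/\kappa})$. We prove a lower bound of the same form when there are no logarithmic divergences. For a class of equations containing $\Phi^4_3$ and generalised KPZ, we prove it up to a power of $|\log\varepsilon|$ in the exponent. In general we obtain the lower bound $\exp(-C\varepsilon^{-\theta})$. Examples show that neither loss can be removed. The support theorem of Hairer and Schönbauer follows, without their assumptions on trees of degree zero.

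## 1 Introduction

The aim of this article is to turn the support theorem for singular stochastic PDEs into an estimate. The prototype of such theorems is due to Stroock and Varadhan [SV72]: with positive probability, the solution of a Stratonovich equation stays within distance $\varepsilon$ of any given solution of the associated control problem. We ask how small this probability is for subcritical systems

$$\partial_t u_i=\mathcal L_iu_i+F_i(u,\nabla u,\dots)+\sum_jF_i^j(u,\nabla u,\dots)\,\xi_j \tag{1.1}$$

driven by independent white noises.

In the theory of [Hai14, BHZ19, CH16, BCCH21], the solution of (1.1) is a locally Lipschitz function of the BPHZ model

$$\hat Z=\lim_{\delta\to0}\mathcal R^{g^\delta}Z(\xi^\delta).$$

Here $Z(\xi^\delta)$ is the canonical lift of the mollified noise, $\mathcal R$ is the action of the renormalisation group $\mathcal G$, and the characters $g^\delta\in\mathcal G$ usually diverge. Hairer and Schönbauer [HS22] showed that, for a subgroup $\mathcal H\subset\mathcal G$ and some $g_\star\in\mathcal G$,

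$$\operatorname{supp}\hat Z=\overline{\{\mathcal R^gZ(f):\ g\in g_\star\mathcal H,\ f\text{ smooth}\}}. \tag{1.2}$$

Their proof needs additional assumptions on trees of degree zero, and it gives no estimate on the probability of a ball.

Part of the cost of entering a ball is easy to predict. To make $\xi$ of size $\varepsilon$ in $\mathcal C^{-|\mathfrak s|/2-\kappa}$, one must suppress about $\varepsilon^{-|\mathfrak s|/\kappa}$ Fourier modes. But the counterterms belonging to these modes remain, and they are large. Finer scales have to cancel them, and the question is how much more this costs.

### 1.1 The main theorem

We work under Assumptions 1 and 2 below, which are the usual power counting condition and self-similarity of the kernels. The noises have degree $-|\mathfrak s|/2-\kappa$ with $\kappa>0$ small. We write $|\tau|_0$ for the degree of a tree at $\kappa=0$.

Let $\|Z;Z'\|$ be the distance between models from [Hai14, Eq. 2.17], taken over a fixed compact set with non-empty interior. Set

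$$\Psi_Z(\varepsilon)=-\log\mathbf P\big(\|\hat Z;Z\|\le\varepsilon\big).$$

For $g\in\mathcal G$, let $\pi g$ be the character that agrees with $g$ on trees with $|\tau|_0=0$ and vanishes on the others. The logarithmic divergences are measured by the element $\mathfrak c$ of the Lie algebra of $\mathcal G$ given by

$$\exp\mathfrak c=\lim_{\delta\to0}\pi\big(g_\star^{-1}\,g^\delta\,(g^{2\delta})^{-1}\,g_\star\big). \tag{1.3}$$

We will see that this limit exists. We call the logarithmic divergences *pure* if, for some representative $g_\star$ of the coset, all trees on which $\mathfrak c$ is non-zero have the same number of noises.

**Theorem 1.1.** *Under Assumptions 1 and 2 there are a connected Lie subgroup $\mathcal H\subset\mathcal G$, a coset $g_\star\mathcal H$ and a number $\theta<\infty$ such that (1.2) holds. Moreover, for every $Z=\mathcal R^gZ(f)$ with $g\in g_\star\mathcal H$ and $f$ smooth, the following bounds hold as $\varepsilon\to0$.*

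1. *In all cases, $\varepsilon^{-|\mathfrak s|/\kappa}\lesssim\Psi_Z(\varepsilon)\lesssim\varepsilon^{-\theta}$.*
2. *If $\mathfrak c=0$, then $\Psi_Z(\varepsilon)\asymp\varepsilon^{-|\mathfrak s|/\kappa}$.*
3. *If the logarithmic divergences are pure, then $\Psi_Z(\varepsilon)\lesssim\varepsilon^{-|\mathfrak s|/\kappa}|\log\varepsilon|^\theta$.*

Thus power divergences change the cost by a constant factor at most. The group $\mathcal H$ is given explicitly in Definition 3.1. One might hope that the second statement is always true, or at least that the exponent is always $|\mathfrak s|/\kappa$. Both are false.

**Theorem 1.2.** *In the following examples Assumptions 1 and 2 hold, the distance is taken over the whole torus, and $Z$ is any model as in Theorem 1.1.*

1. *For the Wick square of the free field on a two-dimensional torus,*
$$\Psi_Z(\varepsilon)\asymp\varepsilon^{-2/\kappa}|\log\varepsilon|^{1+1/\kappa}.$$
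2. *For every $m\ge3$ there is a regularity structure with $m$ noises and $|\mathfrak s|=3$ for which*
$$\Psi_Z(\varepsilon)\gtrsim\varepsilon^{-\frac m8\cdot\frac3\kappa}.$$

**Remark 1.3.** We do not determine the best $\theta$ for a given equation. In particular, we do not know whether the logarithmic factor is needed for $\Phi^4_3$ or for KPZ.

We now compare these results with earlier work. Before [HS22], support theorems were proved for the generalised parabolic Anderson model [CF18] and for $\Phi^4_2$ [TW18]. Full support for the two-dimensional Yang–Mills–Higgs dynamic was recently shown in [BCHZ26]. These results are qualitative. Small ball estimates are known in situations that need no divergent counterterms, such as Gaussian rough paths [Sal22] and the Itô stochastic heat equation [AJM21, FJK23]. Ratios of small ball probabilities for distances involving Wick powers are studied in [GS25].

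Theorem 1.1 uses none of Assumptions 5–8 of [HS22]. We do take two ideas from that article: removing the large-scale cutoff of the kernels to expose constraints between renormalisation constants, and controlling trees with $n$ noises through the Wiener chaos of order $n-1$. Our stochastic input is the BPHZ theorem of Hairer and Steele [HSt24], which builds on [LOTT24].

### 1.2 Applications

If no tree with a noise has $|\tau|_0=0$, then $\mathfrak c=0$ and Theorem 1.1 gives the exact order.

For the $\Phi^p_2$ equations, $\mathcal G$ is abelian and $g^\delta$ performs Wick ordering. Hence $\log g^\delta$ is supported on the Wick square, and the logarithmic divergences are pure.

They are also pure for $\Phi^4_3$, generalised KPZ and the three-dimensional parabolic Anderson model. Indeed, choose the kernels and the mollifier even in space. Then $g^\delta$ vanishes on trees with an odd number of noises, and on two-noise trees with $|\tau|_0=0$. Negative trees have at most five noises, so $\pi g^\delta$ is central and supported on trees with four noises.

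The upper bounds on $\Psi_Z$ pass to every function of the model that is Lipschitz near $Z$. For instance, let $u$ solve generalised KPZ with a smooth initial condition, and suppose that the solution $u_Z$ of the control problem associated to $Z$ exists on $[0,T]$. By [Hai14, Thm 7.8],

$$\mathbf P\Big(\sup_{t\le T}\|u(t)-u_Z(t)\|_\infty\le\varepsilon\Big)\ge\exp\big(-C\varepsilon^{-3/\kappa}|\log\varepsilon|^\theta\big).$$

We make no claim of optimality at the level of solutions.

### 1.3 Outline

We write white noise as a sum of independent layers, one for each dyadic scale, and delete those coarser than $2^{-J}\approx\varepsilon^{1/\kappa}$. The resulting mismatch of counterterms lies in a fixed coset of $\mathcal H$. We then modify the remaining layers one at a time, which leads to a control problem on $\mathcal H$ with drift $\mathfrak c$. If the mismatch is removed by scale $2^{-J'}$, the new noise has relative entropy of order $2^{J'|\mathfrak s|}$ times its squared amplitude.

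Section 3 derives Theorem 1.1 from two propositions. The first describes the constraints on the mismatch and is proved in Section 4. The second solves the control problem and is proved in Section 5. Appendix A proves Theorem 1.2.

## 2 Notations and assumptions

### 2.1 Conventions on notation

We fix an integer scaling $\mathfrak s$ on $\mathbb R^d$. We write $|p|$ for the Euclidean norm, $|p|_{\mathfrak s}=\sum_i|p_i|^{1/\mathfrak s_i}$ and $\lambda^{\mathfrak s}x=(\lambda^{\mathfrak s_i}x_i)_i$. The operator

$$(S\eta)(x)=2^{-|\mathfrak s|/2}\eta(2^{-\mathfrak s}x)$$

preserves the law of white noise. We write $\eta^\delta$ for the convolution of $\eta$ with a fixed smooth, compactly supported mollifier at scale $\delta\le1$.

The noise in Theorem 1.1 may be periodic in any of the coordinate directions. We choose the unit of length and the truncation of the kernels so that all periods are large compared with $1$ and with the supports of the kernels. All other noises live on $\mathbb R^d$ unless we say otherwise.

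### 2.2 Regularity structures

We use the reduced regularity structure of [BHZ19] for a normal, complete, subcritical rule, with abstract integration vanishing on polynomials. A tree $\tau$ with $n(\tau)$ noises has degree $|\tau|=|\tau|_0-n(\tau)\kappa$.

**Assumption 1.** Every node carries at most one noise, noises carry no derivatives, and every kernel edge has positive degree. Every tree other than a noise satisfies $|\tau|_0>-|\mathfrak s|/2$.

Only finitely many trees will be used. We take $\kappa$ so small that, among these, the last inequality also holds for $|\tau|$, that $|\tau|<0$ implies $|\tau|_0\le0$, and that only polynomials have integer degree.

**Assumption 2.** Each kernel, of order $\beta>0$ say, is of the form $K=K^{(0)}$, where

$$K^{(j)}=\sum_{i\ge j}2^{i(|\mathfrak s|-\beta)}K_0(2^{i\mathfrak s}\cdot).$$

Here $K_0\in\mathcal C_c^\infty$ annihilates polynomials up to a large degree, which depends only on the regularity structure.

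This is the standard truncation of a homogeneous Green's function [Hai14, Lem. 5.5]. Indeed, for any smooth truncation $K$, the function $K_0=K-2^{|\mathfrak s|-\beta}K(2^{\mathfrak s}\cdot)$ is smooth, and its moments are adjusted by adding a test function to $K$.

Let $\mathscr T_-$ be the set of unplanted trees of negative degree with at least two noises. We take for $\mathcal G$ the group of characters that vanish on all other trees. Its unit is $\mathbf 1$. It is simply connected and nilpotent, and its Lie algebra $\mathbb R^{\mathscr T_-}$ is graded by $n(\tau)$ and by $|\tau|_0$. We therefore have commuting automorphisms

$$(\Lambda_Ag)(\tau)=A^{n(\tau)}g(\tau),\qquad(\mathsf Dg)(\tau)=2^{-|\tau|_0}g(\tau),$$

and $\pi=\lim_{j\to\infty}\mathsf D^{-j}$ is a homomorphism. The action $\mathcal R^g$ maps $\mathbf\Pi$ to $\mathbf\Pi M^g$ and satisfies $\mathcal R^{gh}=\mathcal R^g\mathcal R^h$.

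For a smooth random model and $\tau\in\mathscr T_-$, one has

$$\mathbf E(\mathbf\Pi M^k\tau)(0)=\mathbf E(\mathbf\Pi\tau)(0)+k(\tau)+\cdots, \tag{2.1}$$

where the omitted terms involve only trees with fewer noises. So there is a unique $k\in\mathcal G$ that *centres* $\mathbf\Pi$, in the sense that (2.1) vanishes on $\mathscr T_-$. It is a polynomial in finitely many of the numbers $\mathbf E(\mathbf\Pi\tau)(0)$.

Let $\mathbf\Pi_j^\eta$ be the canonical lift of $\eta$ for the kernels $K^{(j)}$, $j\in\mathbb Z$. For a smooth, centred, stationary noise, the character $g_j(\eta)$ that centres $\mathbf\Pi_j^\eta$ is the BPHZ character. In particular $g^\delta=g_0(\xi^\delta)$. Scaling gives

$$g_j(A\eta)=\Lambda_Ag_j(\eta),\qquad g_{j+1}(\eta)=\mathsf Dg_j(S\eta). \tag{2.2}$$

We write $T_f$ for the shift operator, which is characterised by $T_f\mathcal R^gZ(h)=\mathcal R^gZ(h+f)$.

**Lemma 2.1.** *Measure $f$ in $\mathcal C^r$ with $r$ large, and take all norms over sufficiently large compact sets. The following maps are Lipschitz on bounded sets, with polynomially growing constants.*

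1. *The maps $(g,Z)\mapsto\mathcal R^gZ$ and $(f,Z)\mapsto T_fZ$.*
2. *The map $(\mathcal R^gZ(h),f)\mapsto(\mathbf\Pi^{h+f}_{K+R}M^g\tau)(\varphi)$. Here $\varphi$ is a fixed test function and $\mathbf\Pi_{K+R}$ is the canonical lift for the kernels $K+R$, where $R\in\mathcal C_c^\infty$ annihilates the same polynomials as $K$.*

*Proof.* We follow the construction of $T_f$ in [HM18] and [HS22, Thm 2.4]. Add a copy of every type, with degree larger by $|\mathfrak s|$, and allow any edge to be replaced by its copy. No new negative trees appear, so $\mathcal G$ acts on the enlarged structure. Let the new noises stand for $f$ and the new kernels for $R$.

The map that replaces each edge by the sum of itself and its copy commutes with $M^g$. It therefore expresses $\mathbf\Pi^{h+f}_{K+R}M^g\tau$ through the enlarged renormalised model. Since all new trees have positive degree, that model is recovered from $\mathcal R^gZ(h)$ and $f$ by finitely many applications of [Hai14, Prop. 3.31, Thm 5.14]. Each of these is a bounded multilinear operation, which gives the second claim. The first follows because $T_fZ$ and $\mathcal R^gZ$ are given by bounded polynomial expressions in the enlarged model and in $(g,Z)$ respectively [HM18, BHZ19]. ∎

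### 2.3 Driving noises

We say that a centred stationary noise $\eta$ has *spectral bound* $w$ if

$$\operatorname{Var}F(\eta)\le\mathbf E\int w(p)\,|\widehat{\nabla F(\eta)}(p)|^2\,dp$$

for all cylindrical $F$. Spectral bounds add under independent sums, and $S\eta$ has spectral bound $w(2^{\mathfrak s}\cdot)$.

Put $\bar\kappa=3\kappa/4$. Let $\|\eta\|$ be the least $B$ such that $B^2(1+|p|_{\mathfrak s})^{2\bar\kappa}$ is a spectral bound. Define $[\eta]$ in the same way with $B^2|p|_{\mathfrak s}^{2\bar\kappa}$. Then $\|\eta\|\le[\eta]$ and $[S^{-1}\eta]=2^{-\bar\kappa}[\eta]$.

We use the BPHZ theorem in the following form [HSt24, Thm 2.33 and Secs 5–7]; see also [BH23].

**Theorem 2.2.** *If $\|\eta\|\le B$, then $\mathcal R^{g_0(\eta^\delta)}Z(\eta^\delta)$ converges in every $L^q$ as $\delta\to0$. The moments of its norm on a compact set are bounded uniformly in $\delta$, and the bounds depend on $\eta$ only through $B$.*

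All our smooth stationary noises $h$ have moments of every order, as do their derivatives. Let $\|h\|_*$ be the $L^q$ norm of the $\mathcal C^r$ norm of $h$ on the unit ball, with $q$ and $r$ large and fixed.

**Lemma 2.3.** *Let $(\eta,h)$ be centred and jointly stationary, with $h$ smooth and $\|\eta\|,\|h\|_*\le B$. Then the limits*

$$\mathsf r(\eta,h)=\lim_{\delta\to0}g_0(\eta^\delta+h^\delta)\,g_0(\eta^\delta)^{-1},\qquad
\mathsf b(\eta+h)=\lim_{\delta\to0}g_0(\eta^\delta+h^\delta)\,g_1(\eta^\delta+h^\delta)^{-1}$$

*exist, and their values on $\tau$ are $O(B^{n(\tau)})$.*

*Suppose also that $B\ge1$, that $\eta'$ is independent of $(\eta,h)$, that $h'$ is smooth, centred and jointly stationary with $(\eta,h)$, and that $\|\eta'\|,\|h'\|_*\le B$. Then*

$$|\mathsf b(\eta+h+\eta')-\mathsf b(\eta+h)|\lesssim B^C\|\eta'\|, \tag{2.3}$$

$$|\mathsf b(\eta+h+h')-\mathsf b(\eta+h)|+|\mathsf r(\eta,h+h')-\mathsf r(\eta,h)|\lesssim B^C\|h'\|_*. \tag{2.4}$$

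*Proof.* For $j\in\{0,1\}$, the character $g_j(\eta^\delta+h^\delta)g_0(\eta^\delta)^{-1}$ centres $\mathbf\Pi=\mathbf\Pi_j^{\eta^\delta+h^\delta}M^{g_0(\eta^\delta)}$. By stationarity, $\mathbf E(\mathbf\Pi\tau)(x)$ is a polynomial in $x$ of bounded degree. As observed in [HS22, Sec. 3.3], its value at $0$ is therefore $\mathbf E(\mathbf\Pi\tau)(\varphi)$ for a fixed test function $\varphi$.

By Lemma 2.1 and Theorem 2.2, this number converges, and it is bounded if $B=1$. The bound for general $B$ follows from (2.2).

Finally, $a\mapsto\mathsf b(\eta+h+a\eta')$ is a polynomial of bounded degree which is $O(B^C)$ for $|a|\le B/\|\eta'\|$. This bounds its coefficients and gives (2.3). The proof of (2.4) is the same. ∎

### 2.4 Non-Gaussian noises

Fix an integer $N>|\mathfrak s|$. A *layer* is a finite sum

$$\zeta=\sum_a\psi_a*F_a(G_a).$$

Here $(G_a)$ is a centred stationary Gaussian field with covariance in $\mathcal C_c^\infty$. The functions $F_a$ are smooth, with bounded derivatives of all positive orders. The vector-valued functions $\psi_a\in\mathcal C^1_c$ annihilate polynomials of degree less than $N$. By the Gaussian Poincaré inequality and the chain rule, a layer has the spectral bound

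$$C\sum_a|\hat\psi_a(p)|^2\lesssim\min(|p|,|p|^{-1})^2. \tag{2.5}$$

We first decompose white noise into layers. Take a real $u\in\mathcal C_c^\infty(\mathbb R)$ with $\int u\ne0$, and set

$$\nu_0(q)=C\int_q^\infty t^{2N-1}|\hat u(t)|^2\,dt,\qquad\nu(p)=\prod_i\nu_0(p_i),\qquad\mu(p)=\nu(2^{-\mathfrak s}p)-\nu(p),$$

where $C$ makes $\nu_0(0)=1$. The function $\nu_0$ is even, non-negative and Schwartz. It is the Fourier transform of a function in $\mathcal C_c^\infty$, because its derivative is. Moreover $1-\nu(p)\asymp\min(1,|p|)^{2N}$. We have

$$\nu_0(q/\lambda)-\nu_0(q)=Cq^{2N}\int_{1/\lambda}^1t^{2N-1}|\hat u(tq)|^2\,dt.$$

Telescoping the product thus gives $\mu=\sum_ip_i^{2N}\mu_i$, where each $\mu_i\ge0$ is the Fourier transform of a function in $\mathcal C_c^\infty$.

The *standard layer* $\zeta^\infty$ has independent components of the form $\sum_i\partial_i^NG_i$, where the $G_i$ are independent Gaussian fields with spectral densities $\mu_i$. To see that it is a layer, take a parametrix $\delta_0=\Delta^lu_1+u_2$ with $u_1,u_2\in\mathcal C_c^{N+1}$ and write

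$$\partial_i^NG_i=\partial_i^Nu_1*\Delta^lG_i+\partial_i^Nu_2*G_i.$$

Its spectral density is $\mu$. So for independent copies $\zeta_j^\infty$, the sum $\sum_{j\in\mathbb Z}S^{-j}\zeta_j^\infty$ is a white noise.

In this representation every $F_a$ is the identity. For $L\ge1$, let $\zeta^L$ be obtained by using $L\chi(\cdot/L)$ instead, where $\chi\in\mathcal C_c^\infty$ is the identity on $[-1,1]$. Then (2.5) holds uniformly in $L$, and Gaussian tail bounds give

$$\|\zeta^L-\zeta^\infty\|_*\lesssim e^{-cL^2}. \tag{2.6}$$

For $A>0$, let $\mathcal N_A$ be the class of noises $\eta=\sum_jS^{-j}\zeta_j$ whose layers $\zeta_j$ are independent, vanish for very negative $j$, and equal $A\zeta^\infty_j$ for large $j$. We record three properties.

First, $\eta=A\xi+h$, where $\xi$ is white and $h=\sum_jS^{-j}(\zeta_j-A\zeta_j^\infty)$ is smooth. The series converges because $\|S^{-j}\zeta\|_*\lesssim2^{j|\mathfrak s|/2}\|\zeta\|_*$ for $j\le0$.

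Second, suppose that $\zeta_j=0$ for $j<J$ and that the constants in (2.5) are at most $B^2$. Summing the spectral bounds gives

$$[\eta]\lesssim B\,2^{-J\bar\kappa}. \tag{2.7}$$

Third, if all the $S^{-j}\zeta_j$ have range of dependence at most $1$, then periodising the Gaussian covariances gives a *periodic version* of $\eta$ on any large torus. On sets that are small compared with the periods, it has the same law as $\eta$.

## 3 A support theorem for random models

### 3.1 The group $\mathcal H$

Let $\eta=A\xi+h\in\mathcal N_A$. By (2.2) and Lemma 2.3,

$$g_{-l}(\eta^\delta)\,g_{1-l}(\eta^\delta)^{-1}=\mathsf D^{-l}\mathsf b(S^{-l}\eta^\delta)=\mathbf 1+O(2^{-l\bar\kappa})$$

for $l\ge1$, uniformly in $\delta$. Hence the product

$$\mathsf p(\eta)=\lim_{l\to\infty}\mathsf D^{-l}\mathsf b(S^{-l}\eta)\cdots\mathsf D^{-1}\mathsf b(S^{-1}\eta)$$

converges and is bounded in terms of $[\eta]$. The same holds for $\eta^\delta$, uniformly in $\delta$. We can therefore define $g_{-\infty}(\eta^\delta)=\mathsf p(\eta^\delta)g_0(\eta^\delta)$ and

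$$\mathsf X(\eta)=\lim_{\delta\to0}\lim_{j\to-\infty}g_j(\eta^\delta)\,g_0(A\xi^\delta)^{-1}=\mathsf p(\eta)\,\mathsf r(A\xi,h). \tag{3.1}$$

The two limits commute. The character $\mathsf X(\eta)$ is the mismatch between the counterterms of $\eta$ and those of $A\xi$. By (2.2),

$$\mathsf X(a\eta)=\Lambda_a\mathsf X(\eta),\qquad\mathsf X(S\eta)=\mathsf D^{-1}\big(\mathsf X(\eta)\,\Lambda_A\mathsf b(\xi)\big). \tag{3.2}$$

To describe the constraints on $\mathsf X$, let $\hat P=\lim_{j\to-\infty}\hat K^{(j)}$. This symbol is smooth away from $0$ and satisfies $\hat P(2^{\mathfrak s}p)=2^{-\beta}\hat P(p)$. It acts on the functions $x^ke^{ip\cdot x}$ with $p\neq0$, and we let it act as zero on polynomials.

Write $\mathbf\Pi_{-\infty}$ for the resulting canonical lift, and $\mathbf\Pi_j\tau[h_1,\dots,h_n]$ for the polarisation of $h\mapsto\mathbf\Pi_j^h\tau$. Call $(p_1,\dots,p_n)$ *generic* if $\sum_ip_i=0$ and no proper non-empty subsum vanishes.

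**Definition 3.1.** Let $\mathcal J_n$ be the space of linear combinations $\sigma$ of trees in $\mathscr T_-$ with $n$ noises such that

$$\mathbf\Pi_{-\infty}\sigma[a_1e^{ip_1\cdot x},\dots,a_ne^{ip_n\cdot x}](0)=0$$

for all vectors $a_i$ and all generic $p$. Let $\mathfrak h=\bigoplus_n\mathfrak h_n\subset\mathbb R^{\mathscr T_-}$ be the annihilator of $\bigoplus_n\mathcal J_n$, and set $\mathcal H=\exp\mathfrak h$.

This is an infinitesimal version of the definition in [HS22, Sec. 3.1], without the spatial symmetries imposed there.

**Proposition 3.2.** *The set $\mathcal H$ is a closed subgroup of $\mathcal G$, invariant under $\Lambda_A$ and $\mathsf D$. It contains $g_{-\infty}(\eta^\delta)$ for every $\eta\in\mathcal N_A$.*

By (3.1), all characters $\mathsf X(\eta)^{-1}$ with $\eta\in\mathcal N_1$ then lie in a single coset. This is the coset $g_\star\mathcal H$ of Theorem 1.1. For $\eta\in\mathcal N_A$, put

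$$\mathsf Y(\eta)=\mathsf X(\eta)\,\Lambda_Ag_\star\in\mathcal H.$$

By (3.2), we have $\mathsf Y(S\eta)=\mathsf D^{-1}(\mathsf Y(\eta)\Lambda_Ab)$ with $b=g_\star^{-1}\mathsf b(\xi)\,\mathsf Dg_\star$. In particular $b\in\mathcal H$.

We normalise $g_\star$ as follows. Replacing it by $g_\star e^v$ with $v\in\mathfrak h_n$ changes the $\mathfrak h_n$ component of $\log b$ by $\mathsf Dv-v$, and leaves the lower components unchanged. The map $\mathsf D-1$ is invertible on $\ker\pi$. By induction on $n$, we can thus arrange that $\pi b=b$, without changing $\pi g_\star$.

Since $\mathsf b(\xi)=\lim g^\delta(\mathsf Dg^{2\delta})^{-1}$, the limit (1.3) exists and equals $b$. We conclude that $\mathfrak c\in\mathfrak h$, that $\mathsf D\mathfrak c=\mathfrak c$, and that

$$\mathsf Y(S\eta)=\mathsf D^{-1}\big(\mathsf Y(\eta)\big)\exp(\Lambda_A\mathfrak c),\qquad\eta\in\mathcal N_A. \tag{3.3}$$

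### 3.2 Proof of the main theorem

In Lemma 4.4 we construct finitely many layers $\omega_a=\psi_a*F_a(\varphi_a*\zeta^\infty)$ with bounded $F_a$. Set

$$\zeta(t,L)=\zeta^L+\sum_at_a\omega_a,$$

and let $\zeta_j(t,L)$ be independent copies.

**Proposition 3.3.** *There are constants $L_0$ and $C_0$ with the following property. For every $g\in g_\star\mathcal H$ and all large $J$, there is a noise*

$$\eta=\sum_{J\le j<J+J'}A_jS^{-j}\zeta_j(t_j,L_0+j-J)+\sum_{j\ge J+J'}S^{-j}\zeta_j^\infty \tag{3.4}$$

*with $\mathsf X(\eta)=g^{-1}$. Here $J'\ge J$, $1\le A_j\le A$ and $|t_j|\le1$. For $j\ge J'$ one has $A_j=1$ and $|t_j|\lesssim e^{-c(j-J)^2}$. One can take*

1. *$A=1$ and $J'\le C_0J+O(1)$ in general;*
2. *$A=1$ and $J'\le J+O(1)$ if $\mathfrak c=0$;*
3. *$A=J$ and $J'\le J+C_0\log J+O(1)$ if the logarithmic divergences are pure.*

We also need to know that the model of such a noise is small. Write $\|\cdot\|_\Xi$ for the norm of $\mathcal C^{-|\mathfrak s|/2-\kappa}$ on the torus.

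**Lemma 3.4.** *Let $\eta\in\mathcal N_A$ have a periodic version $\bar\eta$, and suppose that $[\eta]\le1$. Then, uniformly in $\delta$,*

$$\mathbf E\,\|\mathcal R^{g_{-\infty}(\eta^\delta)}Z(\bar\eta^\delta);Z(0)\|\lesssim\mathbf E\|\bar\eta\|_\Xi+[\eta]^2\lesssim[\eta].$$

*Proof.* Consider first $\eta/[\eta]$ in place of $\eta$. On each unit ball, the model has the same law as its counterpart on $\mathbb R^d$. Its norm therefore has bounded moments, by Theorem 2.2, Lemma 2.1 and the bound on $\mathsf p$. In particular $\mathbf E\|\bar\eta\|_\Xi\lesssim[\eta]$.

When the noise is multiplied by a constant, $\Pi_x\tau$ is homogeneous of degree $n(\tau)$, and the coefficient of $\sigma$ in $\Gamma_{xy}\tau$ is homogeneous of degree $n(\tau)-n(\sigma)$. Components of degree zero agree with those of $Z(0)$. Components of degree at least two are $O([\eta]^2)$. Components of degree one involve only trees with one noise. They are not renormalised, and [Hai14, Thm 5.14] bounds them by $C\|\bar\eta\|_\Xi$. ∎

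*Proof of Theorem 1.1, assuming Propositions 3.2 and 3.3.*

**Lower bound on $\Psi_Z$.** Let $\lambda=\varepsilon^{1/\kappa}$. Choose $c\lambda^{-|\mathfrak s|}$ translates $\varphi_x^\lambda$ of a rescaled test function, with disjoint supports. The variables $\lambda^{|\mathfrak s|/2}\xi_1(\varphi^\lambda_x)$ are independent Gaussians with a fixed variance. If $\|\hat Z;Z\|\le\varepsilon$, then each of them lies in a prescribed interval of length $2$. Hence $\Psi_Z(\varepsilon)\gtrsim\lambda^{-|\mathfrak s|}$.

For the upper bounds, note that the event depends only on the noise in a bounded set. We may thus assume that the domain is a torus and that $f$ is periodic. Let $\eta$ be as in (3.4), with $\mathsf X(\eta)=g^{-1}$ and $A\le J$. Write $\langle\xi\rangle$ for the mean of $\xi$ over the torus, and set

$$\xi'=\bar\eta+f+2^{-J}\langle\xi\rangle.$$

**The entropy of $\xi'$.** Decompose $\xi=\langle\xi\rangle+\sum_{j\ge-1}\xi_j$ into independent Gaussian fields. On the non-zero modes, $\xi_{-1}$ has spectral weights $\nu(p)$, and $\xi_j$ has weights $\mu(2^{-j\mathfrak s}p)$ for $j\ge0$. For $j\geq J$ we take $\xi_j$ to be the periodic version of $S^{-j}\zeta_j^\infty$. Then

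$$\xi'=\langle f\rangle+2^{-J}\langle\xi\rangle+\sum_j(\xi_j+h_j).$$

Here $h_{-1}=f-\langle f\rangle-\xi_{-1}$, and $h_j=-\xi_j$ for $0\le j<J$. For $j\ge J$, the field $h_j$ is the $j$th summand of $\bar\eta$ minus $\xi_j$. It vanishes for $j\ge J+J'$.

Let $Q_j$ be the covariance of $\sum_{i>j}\xi_i$. With $q=2^{-j\mathfrak s}p$, its weights are $1-\nu(2^{-\mathfrak s}q)\gtrsim\min(1,|q|)^{2N}$. Put $e_j=A$ for $j<J'$ and $e_j=e^{-c(j-J)^2}$ for $j\ge J'$.

For $j\ge J$, the field $h_j$ is a rescaled sum of terms $\psi_a*V_a$, where $V_a$ is stationary and of finite range, and each derivative of $V_a$ is $O(e_j)$ in $L^2$. The weights of $h_j$ are therefore $O(e_j^2|q|^{2N}(1+|q|)^{-k})$ for every $k$. The same bound is clear for $0\le j<J$. Summing over $p$ gives

$$\mathbf E\langle h_j,Q_j^{-1}h_j\rangle\lesssim e_j^2\,2^{j|\mathfrak s|}.$$

This also holds for $j=-1$.

We realise each $h_j$ by shifting the finer fields, so that scale plays the role of time as in [BG20]. Merge all indices $j\ge J+J'$ into one. Write $\xi_j=B_jW_j$, where the $W_j$ are independent white noises and $h_j$ is a function of $W_j$. Set

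$$v_j=B_j^*\sum_{i<j}Q_i^{-1}h_i.$$

Then $\sum_jB_jv_j=\sum_ih_i$. The $h_i$ are independent and all but one are centred, so

$$\sum_j\mathbf E\|v_j\|_{L^2}^2=\sum_i\mathbf E\langle h_i,Q_i^{-1}h_i\rangle.$$

Each $v_j$ depends only on $(W_i)_{i<j}$. By the Cameron–Martin theorem and the chain rule for entropy, the law of $(W_j+v_j)_j$ has relative entropy $\frac12\sum_j\mathbf E\|v_j\|_{L^2}^2$ with respect to that of $(W_j)_j$. The zero mode adds $O(J)$. Hence

$$H\big(\operatorname{Law}\xi'\,\big|\,\operatorname{Law}\xi\big)\lesssim A^2\,2^{J'|\mathfrak s|}. \tag{3.5}$$

**The model of $\xi'$.** By (3.5), the model $\hat Z(\xi')$ is well defined, and it is the limit in probability of $\mathcal R^{g^\delta}Z(\xi'^\delta)$. Since $g^\delta g_{-\infty}(\eta^\delta)^{-1}\to g$, we obtain

$$\hat Z(\xi')=T_{f+2^{-J}\langle\xi\rangle}\,\mathcal R^g\lim_{\delta\to0}\mathcal R^{g_{-\infty}(\eta^\delta)}Z(\bar\eta^\delta).$$

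All functions $F_a$ in $\zeta(t,L)$ are $O(L)$. By the vanishing moments of the $\psi_a$, testing $S^{-j}\zeta(t,L)$ at scale $\lambda$ therefore gives at most

$$CL\,2^{j|\mathfrak s|/2}\min\big(1,(2^j\lambda)^{-|\mathfrak s|/2-\kappa}\big).$$

So $\|S^{-j}\zeta(t,L)\|_\Xi\lesssim L2^{-j\kappa}$ surely, and the first sum in (3.4) has norm $O(A2^{-J\kappa})$. By (2.7) and Lemma 3.4, the second sum has expected norm $O(2^{-2J\bar\kappa})$. Also $[\eta]^2\lesssim A^22^{-2J\bar\kappa}$. These last two quantities are $O(2^{-J\kappa})$.

Lemma 3.4, Fatou's lemma and Lemma 2.1 now show that $\|\hat Z(\xi');Z\|\le CA2^{-J\kappa}$ with probability at least $1/2$. We combine this with (3.5) and the inequality $\mathbf Q(E)\log(1/\mathbf P(E))\le H(\mathbf Q|\mathbf P)+\log2$. The result is

$$\Psi_Z(CA\,2^{-J\kappa})\lesssim A^2\,2^{J'|\mathfrak s|}. \tag{3.6}$$

The three cases of Proposition 3.3 give the three upper bounds.

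**The support.** The bounds just proved give the inclusion $\supset$ in (1.2). For the converse, fix $\eta\in\mathcal N_1$. The characters $a_\delta=g^\delta g_{-\infty}(\eta^\delta)^{-1}$ converge to $a=\mathsf X(\eta)^{-1}\in g_\star\mathcal H$. Hence $\mathcal R^{aa_\delta^{-1}g^\delta}Z(\xi^\delta)\to\hat Z$. This suffices, since $aa_\delta^{-1}g^\delta=a\,g_{-\infty}(\eta^\delta)\in g_\star\mathcal H$. ∎

## 4 Constraints between renormalisation constants

In this section we prove Proposition 3.2. We introduce the group of characters that preserve all polynomial identities between averages of canonical lifts, and then identify it with $\mathcal H$.

Fix a large torus. For a smooth periodic $h$, let $\Upsilon^h\tau$ be the average over $z$ of $(\mathbf\Pi_{-\infty}^{h(\cdot+z)}\tau)(0)$. We extend $\Upsilon^h$ and $M^g$ multiplicatively to the free commutative algebra generated by trees.

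### 4.1 An algebraic construction

**Lemma 4.1.** *For every $\sigma\in\mathcal J_n$ there is an element $Q$ of this algebra such that $\Upsilon^h(\sigma+Q)=0$ for all $h$. Each monomial of $Q$ has at least two factors that contain a noise.*

*Proof.* By density we may take $h$ to be a trigonometric polynomial. Fix a generic $(q_1,\dots,q_n)$ and let $\lambda=2^{-l}$. Let $B_\lambda(\tau)$ be the average over $z$ of

$$\mathbf\Pi_{-\infty}\tau\big[e^{i\lambda^{\mathfrak s}q_1\cdot x}h(x+z),\dots,e^{i\lambda^{\mathfrak s}q_n\cdot x}h(x+z)\big](0).$$

This is a finite sum over frequencies $p_1,\dots,p_n$ of $h$ with $\sum_ip_i=0$. For small $\lambda$ the tuple $(p_i+\lambda^{\mathfrak s}q_i)_i$ is generic, so $B_\lambda(\sigma)=0$.

We expand $B_\lambda(\tau)$ as $\lambda\to0$. If some kernel edge has all the noises above it, then $B_\lambda(\tau)=\Upsilon^h\tau=0$. Otherwise, fix an assignment of the $n$ arguments to the noises. Apart from the Fourier coefficients of $h$, the term indexed by $p$ is

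$$\prod_v(-i\partial_{y_v})^{\mathfrak n(v)}\prod_e\hat P_e(p_e+\lambda^{\mathfrak s}q_e+y_e)\Big|_{y=0}.$$

Here $\mathfrak n$ is the polynomial decoration and $\hat P_e$ is the symbol of the kernel edge $e$. The quantities $p_e$, $q_e$, $y_e$ are sums over the noises or nodes above $e$.

Call $e$ *soft* if $p_e=0$. Removing the soft edges splits $\tau$ into subtrees $\tau_1,\dots,\tau_k$, in each of which the $p_i$ add up to zero. By homogeneity, every derivative of a soft factor is a power of $\lambda$ times a constant independent of $p$.

Taylor expand the other factors in $\lambda^{\mathfrak s}q+y$, to an order so high that the total error is $o(1)$. This order depends only on the degrees of the edges and on $\mathfrak n$. Each Taylor coefficient is a combination of products of the values of the $\tau_i$, with some polynomial decorations, on the plane waves of frequencies $p$.

Now sum over all $p$ with a given set of soft edges. The sum factorises over the $\tau_i$. Since $\hat P$ acts as zero at frequency zero, each factor is $\Upsilon^h$ of a decorated $\tau_i$.

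If no edge is soft, the contribution is $\Upsilon^h\tau+O(\lambda)$. If some edge is soft, then at least two of the $\tau_i$ contain a noise. Therefore

$$0=B_\lambda(\sigma)=\Upsilon^h\sigma+\sum_\alpha\lambda^\alpha\,\Upsilon^hQ_\alpha+o(1),$$

where the sum is finite and the $Q_\alpha$ are independent of $h$ and of the required form. We take $Q=\operatorname{Re}Q_0$. ∎

Fix bounds on the number of edges and on the total polynomial decoration, large enough to include $\mathscr T_-$ and the trees appearing in Lemma 4.1. Let $\mathcal F$ be the algebra generated by the finitely many trees that obey these bounds. It is stable under every $M^g$. Set

$$\mathcal V=\{F\in\mathcal F:\Upsilon^hF=0\text{ for all }h\},\qquad\mathcal H'=\{g\in\mathcal G:M^g\mathcal V\subset\mathcal V\}.$$

Replacing $h$ by $ah$ and by $S^{-1}h$ shows that $\mathcal V$ is graded by the number of noises and by $|\cdot|_0$. So $\mathcal H'$ is invariant under $\Lambda_A$ and $\mathsf D$.

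If $g\in\mathcal H'$ and $F\in\mathcal V$, then $t\mapsto\Upsilon^hM^{g^t}F$ is a polynomial that vanishes on $\mathbb N$, hence on $\mathbb R$. Thus $\mathcal H'$ is a closed connected subgroup, with a graded Lie algebra $\mathfrak h'$.

For a tree $\tau$ with a noise, $\Upsilon^0M^g\tau$ equals $g(\tau)$ if $\tau\in\mathscr T_-$, and vanishes otherwise. For $v\in\mathfrak h'$ and $\sigma\in\mathcal J_n$, Lemma 4.1 therefore gives

$$0=\Upsilon^0M^{\exp(tv)}(\sigma+Q)=t\,v(\sigma)+O(t^2).$$

We have shown that

$$\mathfrak h'\subset\mathfrak h. \tag{4.1}$$

### 4.2 Rigidity of the BPHZ characters

**Lemma 4.2.** *For periodic $h$ and fixed periodic $f$, the number $\Upsilon^{h+f}M^g\tau$ is a continuous function of the model $\mathcal R^gZ(h)$.*

*Proof.* Let $r$ be large. Choose $\chi_k\in\mathcal C_c^\infty$ such that $\partial^l\hat\chi_k(p)=\delta_{kl}\delta_{p0}$ for all $|k|,|l|\le r$ and all $p$ in the dual lattice. Such functions are obtained by applying differential operators to a mollified high convolution power of the indicator of a period cell. Put

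$$R(x)=\operatorname{Re}\sum_{p\ne0}\sum_{|k|\le r}\partial^k(\hat P-\hat K)(p)\,e^{ip\cdot x}\chi_k(x).$$

The coefficients decay rapidly, so $R\in\mathcal C_c^\infty$. To order $r$, the function $\hat K+\hat R$ agrees with $\hat P$ at the non-zero lattice points, and $\hat R$ vanishes at $0$. Hence $\mathbf\Pi_{-\infty}=\mathbf\Pi_{K+R}$ for periodic inputs.

After averaging over $z$, evaluation at $0$ can be replaced by testing, as in Lemma 2.3. The claim now follows from Lemma 2.1. ∎

**Lemma 4.3.** *For every $\eta\in\mathcal N_A$, the character $g=g_{-\infty}(\eta^\delta)$ belongs to $\mathcal H'$.*

*Proof.* Put $\deg\tau=|\tau|_0-n(\tau)\kappa/2$, which is negative on $\mathscr T_-$. The noise $2^{l\kappa/2}S^{-l}\eta^\delta$ has $[\,\cdot\,]$-norm $O(2^{-l\kappa/4})$. By (2.2), its character $g_{-\infty}$ is

$$k_l(\tau)=2^{-l\deg\tau}g(\tau).$$

By Lemma 3.4, there are realisations $h_l$ of its periodic version such that $\mathcal R^{k_l}Z(h_l)\to Z(0)$ as $l\to\infty$. Lemma 4.2 then gives

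$$w_l:=\Upsilon^{h_l+f}M^{k_l}\to\Upsilon^f$$

pointwise on $\mathcal F$, for every periodic $f$.

We show by induction on the number of noises that $M^{g^{-1}}$ preserves $\mathcal V$. Let $F\in\mathcal V$ be homogeneous, with $n$ noises. Then

$$M^{k_l^{-1}}F=F+\sum_{a>0}2^{la}F_a,$$

where the $F_a$ are independent of $l$ and have fewer than $n$ noises.

By the induction hypothesis, unipotence and the grading, $M^{k_l}$ preserves the part of $\mathcal V$ with fewer than $n$ noises. So $w_l(F_a)=0$ whenever $F_a\in\mathcal V$.

Suppose that some $F_a\notin\mathcal V$. Take the largest such $a$, and choose $f$ with $\Upsilon^fF_a\neq0$. Then

$$0=2^{-la}\,\Upsilon^{h_l+f}F=2^{-la}\,w_l(M^{k_l^{-1}}F)\to\Upsilon^fF_a,$$

which is a contradiction. Hence $g^{-1}\in\mathcal H'$. ∎

### 4.3 First variations

**Lemma 4.4.** *There are a basis $(v_a)$ of $\mathfrak h$, with $v_a\in\mathfrak h_{n_a}$, and layers $\omega_a=\psi_a*F_a(\varphi_a*\zeta^\infty)$, with $F_a\in\mathcal C_c^\infty$, that have the following property. If $\eta\in\mathcal N_1$ has $\zeta_0=\zeta^\infty$, then*

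$$\frac{d}{dt}\Big|_{t=0}\mathsf X(\eta+t\omega_a)(\tau)=v_a(\tau)\qquad\text{whenever }n(\tau)\le n_a. \tag{4.2}$$

*Moreover, $\mathfrak h'=\mathfrak h$.*

*Proof.* Fix $n\ge2$ and non-zero vector-valued $\varphi,\varphi'\in\mathcal C_c^\infty$. Let $G$ be the scalar field $\varphi*\zeta^\infty$, and put $\psi=\check\mu*\varphi'$. Since Hermite polynomials are linearly independent, there is $F\in\mathcal C_c^\infty$ with

$$\mathbf EF^{(k)}(G(0))=\delta_{k,n-1},\qquad0\le k\le n-1.$$

Let $\omega=\psi*F(G)$ and $\chi(x)=\mathbf E[\zeta^\infty(x)G(0)]$, so that $\chi=\check\mu*\varphi(-\,\cdot)$.

We differentiate the moments of $\eta+t\omega$ at $t=0$ and use Gaussian integration by parts. The derivatives of the moments of order less than $n$ vanish. That of the moment of order $n$ is the symmetrisation of $n\int\psi_z\otimes\chi_z^{\otimes(n-1)}dz$, where $\psi_z=\psi(\cdot-z)$.

The approximations in (3.1) are polynomials in $t$ of bounded degree, so we may differentiate under the limits. By (2.1), we obtain (4.2) for the element $v$ supported on trees with $n$ noises and given by

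$$v(\tau)=-n\lim_{j\to-\infty}\int\mathbf\Pi_j\tau[\psi_z,\chi_z,\dots,\chi_z](0)\,dz.$$

Multiplying $\mathsf X$ by fixed characters does not affect (4.2). By Lemma 4.3, we have $\mathsf X(\eta+t\omega)\mathsf X(\eta)^{-1}\in\mathcal H'$. Since $\mathfrak h'$ is graded, it follows that $v\in\mathfrak h'$.

Now let $\sigma$ be a combination of trees with $n$ noises that is annihilated by all such $v$. We claim that $\sigma\in\mathcal J_n$. Let $\mathcal A_j(p)$ be the expression in Definition 3.1, formed with $\mathbf\Pi_j$. Polarisation and the Fourier transform give

$$\lim_{j\to-\infty}\int_{\sum p_i=0}\mathcal A_j(p)\prod_i\mu(p_i)\hat\varphi_i(p_i)\,dp=0$$

for all scalar $\varphi_i\in\mathcal C_c^\infty$. By differentiating the $\varphi_i$, we may insert any polynomial in $p$. We insert a high power of $\Theta(p)=\prod_I|\sum_{i\in I}p_i|^2$, where $I$ runs over the proper non-empty subsets.

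One has $|\partial^k\hat K^{(j)}(p)|\lesssim|p|_{\mathfrak s}^{-\beta-|k|_{\mathfrak s}}$, uniformly in $j$. So for large $r$ the functions $\Theta^r\mathcal A_j$ obey a common polynomial bound, and dominated convergence applies. As the $\varphi_i$ are arbitrary, $\mathcal A_{-\infty}(p)\prod_i\mu(p_i)=0$ almost everywhere. Since $\mu$ is analytic and not identically zero, continuity gives $\mathcal A_{-\infty}(p)=0$ for all generic $p$. This proves the claim.

The span of the elements $v$ thus contains $\mathfrak h_n$ and is contained in $\mathfrak h'$. Together with (4.1), this completes the proof. ∎

It follows that $\mathcal H=\mathcal H'$, which proves Proposition 3.2.

**Remark 4.5.** On a torus, Theorem 1.1 covers every model $\mathcal R^gZ(f)$, $g\in\mathcal G$, that lies in the support. Indeed, for such a model, (1.2) shows that $\mathcal R^{g_\star^{-1}g}Z(0)$ is a limit of models $\mathcal R^{k_l}Z(h_l)$ with $k_l\in\mathcal H'$. Lemma 4.2 then gives $g_\star^{-1}g\in\mathcal H'$.

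## 5 The construction of the shift

### 5.1 Modifying one scale

We first show that the effect of one layer can be controlled uniformly in the coarser layers. Let $m_0$ be a large integer. Call $\eta\in\mathcal N_1$ *prepared* if its layers with $j\ge0$ are standard, and those with $j<0$ are of the form $A_j\zeta_j(t_j,L_j)$ with

$$|t_j|\le1,\qquad L_j\ge1,\qquad0\le A_j\le2^{1+|j|/m_0}.$$

**Lemma 5.1.** *There are $m_0$, $L_0$ and an open neighbourhood $U$ of $\mathbf 1$ in $\mathcal H$ such that the following hold uniformly over prepared $\eta$.*

1. *If $\eta'$ is obtained by halving all layers with $j\ge0$, then $\mathsf Y(\eta)^{-1}\mathsf Y(\eta')$ lies in a fixed compact set.*
2. *Let $\eta_{t,L}$ be obtained by replacing the layer $j=0$ by $\zeta(t,L)$. For all $u\in U$ and $L\ge L_0$, there is $t$ with $|t|\le1$ such that*
$$\mathsf Y(\eta_{t,L})=\mathsf Y(\eta)\,u,\qquad|t|\lesssim|u-\mathbf 1|+e^{-cL^2}.$$

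*Proof.* Let $\eta'$ be either the noise in the first claim, or $\eta_{t,\infty}$ with $|t|\le1$. The factors $\mathsf r$ in (3.1) are bounded by Lemma 2.3. To bound $\mathsf Y(\eta)^{-1}\mathsf Y(\eta')$, it therefore suffices to bound $\mathsf p(\eta)^{-1}\mathsf p(\eta')$.

Put $b_l=\mathsf D^{-l}\mathsf b(S^{-l}\eta)$ and $P_l=b_l\cdots b_1$, and define $b_l'$, $P_l'$ from $\eta'$ in the same way. Split $S^{-l}\eta=h+\eta_1+\eta_2$ into the contributions of the layers with $j<-l$, with $-l\le j<0$, and with $j\ge0$. Then

$$\|h\|_*+\|\eta_1\|\lesssim2^{l/m_0},\qquad\|\eta_2\|\lesssim2^{-l\bar\kappa}.$$

The noise $S^{-l}\eta'$ has the same $h$ and $\eta_1$, and its third part obeys the same bound. Lemma 2.3 gives

$$|b_l|+|b_l'|\lesssim2^{Cl/m_0},\qquad|b_l-b_l'|\lesssim2^{Cl/m_0}\,2^{-l\bar\kappa}.$$

Nilpotency gives $|P_l|\lesssim(l\,2^{l/m_0})^C$. The constants $C$ here do not depend on $m_0$. Now

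$$P_l^{-1}P_l'=\big(P_{l-1}^{-1}\,b_l^{-1}b_l'\,P_{l-1}\big)\,P_{l-1}^{-1}P_{l-1}'. \tag{5.1}$$

If $m_0$ is large, the first factor is $\mathbf 1+O(2^{-l\bar\kappa/2})$. So $P_l^{-1}P_l'$ is uniformly bounded, which proves the first claim.

Apply the same argument to the pair $\eta_{t,\infty}$, $\eta_{t,L}$. By (2.4) and (2.6), the factors $\mathsf r$ differ by $O(e^{-cL^2})$. The first factor in (5.1) is now

$$\mathbf 1+O\big(\min(2^{-l\bar\kappa/2},\,2^{Cl}e^{-cL^2})\big).$$

Set $u_L(t)=\mathsf Y(\eta)^{-1}\mathsf Y(\eta_{t,L})\in\mathcal H$. Summing over $l$ and decreasing $c$, we obtain

$$|u_\infty(t)|\lesssim1,\qquad|u_L(t)-u_\infty(t)|\lesssim e^{-cL^2},\qquad|t|\le1.$$

These maps are polynomials of bounded degree, so the same bounds hold for their derivatives.

We have $u_\infty(0)=\mathbf 1$. By Lemma 4.4, the differential of $u_\infty$ at $0$ is triangular in the basis $(v_a)$, with ones on the diagonal. Its inverse is thus uniformly bounded. The inverse function theorem gives the second claim. ∎

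### 5.2 A control problem on $\mathcal H$

Consider the automorphism $\vartheta(z)=e^{-\mathfrak c}\,\mathsf D^{-1}(z)\,e^{\mathfrak c}$ of $\mathcal H$ and the controlled recursion

$$z_{i+1}=\vartheta(u_i^{-1}z_i),\qquad u_i\in U. \tag{5.2}$$

**Lemma 5.2.** *For every compact subset of $\mathcal H$ there is an $m$ such that each of its points can be steered to $\mathbf 1$ in $m$ steps of (5.2).*

*Proof.* The points that can be steered to $\mathbf 1$ in $m$ steps form the set $U\,\vartheta^{-1}(U)\cdots\vartheta^{1-m}(U)$. These sets are open and increase with $m$, so it suffices to show that they cover $\mathcal H$.

Take a basis of $\mathfrak h$ that is homogeneous for both gradings, ordered by increasing number of noises. Let $\mathcal H^k$ be the exponential of the span of all but the first $k$ basis vectors. These subgroups are normal and invariant under $\vartheta$. On $\mathcal H^k/\mathcal H^{k+1}\simeq\mathbb R$, the map $\vartheta$ acts as multiplication by a number in $(0,1]$. Hence finitely many controls from $U\cap\mathcal H^k$ move any point of $\mathcal H^k$ into $\mathcal H^{k+1}$. We conclude by induction on $k$. ∎

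*Proof of Proposition 3.3.* Put $y=g^{-1}g_\star\in\mathcal H$. We need $\mathsf Y(\eta)=y$. By (3.3), it suffices that for some $i$,

$$\mathsf Y(S^i\eta)=\mathsf D^{-i}(y)\,e^{i\mathfrak c}. \tag{5.3}$$

We choose the layers in increasing order. At time $i\ge J$, let $\eta_i$ be the noise that has no layers below $J$, has the layers already chosen for $J\le j<i$, and has the layers $A_i\zeta_j^\infty$ for $j\ge i$.

In the pure case, $\Lambda_A\mathfrak c=A^n\mathfrak c$ for some $n\geq2$. In the other cases we only use $A_i=1$. So $\Lambda_{A_i}\mathfrak c=A_i^n\mathfrak c$ throughout. We keep track of a real number $s_i$ and of the error

$$z_i=\Lambda_{A_i}^{-1}\Big(\mathsf Y(S^i\eta_i)^{-1}\,\mathsf D^{-i}(y)\,e^{s_i\mathfrak c}\Big).$$

We start with $s_J=0$. The law of $S^J\eta_J/A_J$ is fixed and $A_J\ge1$, so $z_J$ lies in a compact set that depends only on $g$.

We use three operations. The amplitude will be halved at most once in any $m_0$ steps, so $S^i\eta_i/A_i$ is always prepared.

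- *Step.* Given $u_i\in U$, choose the $i$th layer $A_i\zeta_i(t_i,L_0+i-J)$ by Lemma 5.1(2). Keep the amplitude and put $s_{i+1}=s_i+A_i^n$. By (3.3), the error evolves by (5.2).
- *Halving.* When $z_i=\mathbf 1$, replace $A_i$ by $A_i/2$. By Lemma 5.1(1), the new error lies in a fixed compact set.
- *Adjusting.* Change $s_i$ by a bounded amount. This multiplies $z_i$ by a bounded element.

By Lemma 5.2, there is an $m\ge m_0$, independent of $g$ and $J$, such that $m$ steps restore $z=\mathbf 1$ after a halving, an adjustment, or both. Similarly, the initial error is removed in $m'\ge m$ steps, where $m'$ depends only on $g$. Once $z=\mathbf 1$, steps with $u=\mathbf 1$ preserve this.

Our goal is a time $J'$ at which the amplitude is $1$, the error is $\mathbf 1$, and the *deficit* $i-s_i$ is zero. The deficit starts at $J$, and each step decreases it by $A_i^n-1$.

In the general case, take $A_i=1$ and remove the initial error. Then increase $s$ by $1$ and restore $z=\mathbf 1$, and do this $J$ times. This gives $J'=(m+1)J+m'$.

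If $\mathfrak c=0$, the error does not depend on $s$. We may start with $s_J=J$ and take $J'=J+m'$.

In the pure case, start with amplitude $2^q$. For $p=q,\dots,1$, take $m_p$ steps at amplitude $2^p$ and then halve it. We require $m_q\ge m'$ and $m_p\ge m$, so that the error can be made $\mathbf 1$ before each halving. The remaining deficit is

$$J-\sum_{p=1}^qm_p(2^{pn}-1).$$

Choose $q$ as large as possible such that this is non-negative for the smallest allowed $m_p$. Then $2^q\le J$. Next increase $m_q,\dots,m_1$ in turn, each as far as possible while the deficit stays non-negative. This adds $O(1)$ to $m_q$ and at most $2^{n+1}$ to every other $m_p$. It leaves a deficit smaller than $2^n$, which one adjustment and $m$ further steps remove. Hence $J'\le J+C_0\log J+O(1)$.

In each case we continue from time $J'$ to time $J+J'$ with $u_i=\mathbf 1$. For these steps, Lemma 5.1 gives $|t_i|\lesssim e^{-c(i-J)^2}$. The noise $\eta=\eta_{J+J'}$ has the form (3.4) and satisfies (5.3). ∎

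## Appendix A Proof of Theorem 1.2

Write $E_\varepsilon=\{\|\hat Z;Z\|\le\varepsilon\}$. On this event, $\|\xi-f\|_\Xi\lesssim\varepsilon$. By Lemma 2.1, the integral of each $\hat{\mathbf\Pi}\tau$ over the torus is also bounded on $E_\varepsilon$, uniformly in $\varepsilon\le1$.

### A.1 The Wick square

Take $d=2$, the Euclidean scaling, and one kernel with $\hat P(p)=|p|^{-1}$. The only tree in $\mathscr T_-$ is $\mathcal I(\Xi)^2$, and $\mathcal G=\mathcal H=\mathbb R$.

For a layer $\zeta$ with spectral density $\mu_\zeta$, put $V(\zeta)=(2\pi)^{-2}\int|p|^{-2}\mu_\zeta(p)\,dp$. Adding an independent summand $S^{-j}\zeta$ to a noise decreases $\mathsf X$ by $V(\zeta)$, for every $j$. Also $|V(\zeta^L)-V(\zeta^\infty)|\lesssim e^{-cL^2}$.

In (3.4), take $L_0$ large, $t_j=0$, $J'=J+1$ and $A_J=A$. Then

$$\mathsf X(\eta)=J\,V(\zeta^\infty)-A^2\,V(\zeta^{L_0})+O(1),$$

where the last term does not depend on $A$. So any prescribed value is attained with $A\asymp\sqrt J$. Now (3.6) gives $\Psi_Z(C\sqrt J\,2^{-J\kappa})\lesssim J\,2^{2J}$, which is the required upper bound.

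For the lower bound, let $\xi_p$ be the orthonormal Fourier coefficients of $\xi$. On $E_\varepsilon$ we have, for every $M$,

$$\Big|\sum_p|\hat K(p)|^2\big(|\xi_p|^2-1\big)\Big|\lesssim1,\qquad\sum_{|p|\le M}|\hat K(p)|^2|\xi_p|^2\lesssim1+\varepsilon^2M^{2\kappa}.$$

Choose $M^{2\kappa}=c\,\varepsilon^{-2}|\log\varepsilon|$ with $c$ small. Since $\sum_{|p|\le M}|\hat K(p)|^2\gtrsim\log M$, the event $E_\varepsilon$ forces

$$\sum_{|p|>M}|\hat K(p)|^2\big(|\xi_p|^2-1\big)\gtrsim\log M.$$

The coefficients of this sum are $O(M^{-2})$, and so is the sum of their squares. Bernstein's inequality gives

$$\Psi_Z(\varepsilon)\gtrsim M^2\log M\asymp\varepsilon^{-2/\kappa}|\log\varepsilon|^{1+1/\kappa}.\qquad∎$$

### A.2 Two competing logarithms

Take $d=3$, the Euclidean scaling, $m$ noises and $\alpha=1/8$. Let $K$ have symbol $|p|^{-3/2-\alpha}$, and put $u=K*\xi$, which takes values in $\mathbb R^m$. For $q\in\{2,4\}$, let $K_q$ be a truncation of $|x|^{-1-q\alpha}$.

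Write $U_a=\mathcal I(\Xi_a)$. Let $V$ and $V'$ range over products of any number of factors $U_a$ and at most one factor $\partial_iU_a$. Up to polynomial decorations, our trees are the noises, the trees $V$, and the trees $V\,\mathcal I_q(V')$.

Apart from the noises, all these trees have $|\tau|_0\ge\alpha-1$. Contractions therefore create no new derivatives. A negative subtree containing $\mathcal I_q$ must contain both differentiated factors. It follows that the rule is complete and satisfies Assumption 1.

Let $\sigma_q$ be the combination of trees with $|\tau|_0=0$ whose canonical lift is

$$(\mathbf\Pi\sigma_q)(x)=-\int K_q(x-y)\,\nabla_x\!\cdot\!\nabla_y|u(x)-u(y)|^q\,dy.$$

The character $g^\delta$ vanishes on trees with an odd number of noises and on $U_a\partial_iU_b$. The only other proper negative subtrees are the trees $\partial_iU_a\,\mathcal I_4(\partial_iU_b)$ inside $\sigma_4$. Contracting one of them sets $x=y$ in a remaining factor that is quadratic in $u(x)-u(y)$, so these terms cancel. Hence renormalising $\sigma_q$ just subtracts its expectation.

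Let $a_q(r)$ be the average of $r^{-q\alpha}|u(x+re)-u(x)|^q$ over $x$ in the torus and over unit vectors $e$. Since the increments are Gaussian, there is $v>0$ such that

$$\mathbf Ea_2(r)\to mv,\qquad\mathbf Ea_4(r)\to m(m+2)v^2\qquad(r\to0).$$

The covariance of two even polynomials of Gaussians is bounded by a constant times the square of the underlying covariance. By Parseval's identity and $\alpha<1/4$,

$$\operatorname{Var}a_q(r)\lesssim r^{-4\alpha}\sum_{p\ne0}\min(1,r|p|)^4\,|p|^{-6-4\alpha}\lesssim r^3.$$

This bound is uniform under mollification. Consequently

$$T_q(\rho)=\int_0^\rho\big(a_q(r)-\mathbf Ea_q(r)\big)\frac{dr}r$$

is $O(\rho^{3/2})$ in $L^2$. It lies in the Wiener chaoses of order at most four, so hypercontractivity gives

$$\mathbf P\big(|T_q(\rho)|>1\big)\lesssim\exp(-c\rho^{-3/4}). \tag{A.1}$$

For smooth $u$, integration by parts shows that the mean of $\mathbf\Pi\sigma_q$ over the torus is the mean of $\int\Delta K_q(x-y)|u(x)-u(y)|^q\,dy$. Near the origin, $\Delta K_q$ is a positive multiple of $|x|^{-3-q\alpha}$ plus a smooth function. Removing the mollification, we find that the mean of $\hat{\mathbf\Pi}\sigma_q$ is

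$$C_q\,T_q(1)+O(1+\|u\|_\infty^q),\qquad C_q>0.$$

So $T_2(1)$ and $T_4(1)$ are bounded on $E_\varepsilon$.

Put $r_0=\varepsilon^{1/\kappa}$, $\ell=|\log r_0|$ and $\rho=r_0^{m/2}$. On $E_\varepsilon$ we have $a_2(r)\lesssim\varepsilon^2r^{-2\kappa}+r^{2-2\alpha}$, so $\int_{r_0}^1a_2\,dr/r$ is bounded. Suppose that in addition $|T_2(\rho)|\le1$ and $|T_4(\rho)|\le1$. Then

$$\int_\rho^{r_0}a_2\,\frac{dr}r\ge(1-o(1))\,mv\,\frac{m\ell}2,\qquad\int_\rho^{r_0}a_4\,\frac{dr}r\le(1+o(1))\,m(m+2)v^2\,\frac{m\ell}2.$$

On the other hand, $a_2^2\le a_4$ and $\int_\rho^{r_0}dr/r=(m-2)\ell/2$. The Cauchy–Schwarz inequality therefore gives

$$m^2\le(1+o(1))(m-2)(m+2),$$

which is false for small $\varepsilon$. Thus $E_\varepsilon$ implies that $|T_2(\rho)|>1$ or $|T_4(\rho)|>1$. By (A.1), $\Psi_Z(\varepsilon)\gtrsim\rho^{-3/4}=\varepsilon^{-3m/(8\kappa)}$. ∎
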